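\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Tr}{\operatorname{trace}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}_1}
\newcommand{\Hus}{\widetilde W_\hbar}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}

\begin{document}

\title[The Hartree equation uniformly in $\hbar$]{A Short Derivation of the Hartree Equation, Uniformly in the Planck Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Golse, Paul and Pulvirenti proved that the quantum mean-field limit is uniform in $\hbar$ in two settings: with rate $(\log\log N)^{-1/2}$ for Lipschitz forces and T\"oplitz data, and with rate $1/N$ for analytic data and short times. We give short proofs of both theorems. The first follows from a single Gronwall inequality, free of $\hbar$, for the difference between the Heisenberg positions and momenta of the two dynamics. This argument applies to every one-particle initial state and improves the rate to $N^{-1/2+o(1)}$. The second is reduced to summing two geometric series.
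\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Phi$ be a real, even potential on $\R^d$. In the mean-field scaling, $N$ quantum particles interacting through $\Phi$ have the Hamiltonian
$$
H_N:=\tfrac12\sum_{k=1}^N|p_k|^2+\frac1{2N}\sum_{k,l=1}^N\Phi(x_k-x_l),\qquad p_k:=-i\hbar\nabla_{x_k}.
$$
Given a density operator $F^{in}$ on $L^2(\R^d)$, that is, a nonnegative operator of trace one, let $F^N(t)$ solve
\begin{equation}\label{vN}
i\hbar\,\partial_tF^N=[H_N,F^N],\qquad F^N(0)=(F^{in})^{\otimes N}.
\end{equation}
Its marginal $F^N_j(t)$ is obtained by tracing out the last $N-j$ particles. The mean-field limit asserts that $F_j^N(t)$ approaches $F(t)^{\otimes j}$ as $N\to\infty$, where $F(t)$ solves the Hartree equation
\begin{equation}\label{H}
i\hbar\,\partial_tF=\big[\tfrac12|p|^2+\Phi\star\rho_t,F\big],\qquad F(0)=F^{in},
\end{equation}
and $\rho_t$ is the position density of $F(t)$.

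For fixed $\hbar$ this limit is well understood \cite{Spohn,BGM,Pickl}, and so is its classical counterpart \cite{BH,Dob}. Golse, Paul and Pulvirenti \cite{GPP} obtained two estimates that hold uniformly in $\hbar$. Their Theorem 3.1 treats $C^{1,1}$ potentials and T\"oplitz data on arbitrary time intervals. Their Theorem 3.2 treats analytic potentials and data for short times.

Their proof of the first theorem derives the mean-field limit twice. For small $\hbar$ it invokes the quantum Monge--Kantorovich estimate of Golse, Mouhot and Paul \cite{GMP}, which leaves an error of order $\sqrt\hbar$. For the remaining values of $\hbar$ it proves a trace-norm estimate by iterating the BBGKY hierarchy. An optimization in $\hbar$ joins the two. Guo, Liang and Wang \cite{GLW} recently replaced the hierarchy by a relative entropy estimate, and reached the rate $(\log N)^{-1/4}$ under further conditions on the data. The trace-norm step can also be shortened with the mixed-state versions of Pickl's method \cite{Ana,LW}. These variants still need \cite{GMP}, a second derivation and the optimization. By another route, Golse and Paul \cite{GP} obtained the rate $N^{-1/2}$ for the first marginal in a dual Sobolev norm, but for much smoother potentials.

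Here we derive the limit once, for all $\hbar$. In the Heisenberg picture both dynamics obey Newton's equations, with the same initial values and on the same Hilbert space. We subtract these equations and apply Gronwall's lemma, as in the classical coupling argument of McKean and Sznitman \cite{Szn}. The source term is bounded by the variance of a sum of independent random variables. The one quantum difficulty is to estimate $f(X)-f(Y)$ when $f$ is Lipschitz and $X$ does not commute with $Y$. This costs a logarithm, a phenomenon known in operator theory (see Aleksandrov--Peller \cite{AP} and, for several variables, Nazarov--Peller \cite{NP}). Lemma \ref{lip} gives a short proof of the form we need. No hierarchy, quantum transport distance, T\"oplitz calculus or interpolation in $\hbar$ is used.

Several other devices are borrowed. The Heisenberg picture appears in the mean-field works \cite{FGS,ES,GP}. We purify the initial state as in \cite{Ana,LW}, and our weighted norm is inspired by Pickl's count of particles outside the condensate \cite{Pickl}. For the analytic theorem we keep the Fourier form of the hierarchy from \cite{GPP}. We replace the term-by-term comparison of Dyson series made there by a contraction estimate with a shrinking radius of analyticity. This technique comes from the Cauchy--Kowalevski theory of Asano and Caflisch \cite{Asano,Caf}, and was used for the Boltzmann hierarchy by Ukai \cite{Ukai}.

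Section \ref{notions} fixes notation and Section \ref{results} states the theorems. Part \ref{partA} treats analytic data and Part \ref{partL} treats Lipschitz forces. The two parts can be read independently, and neither uses any estimate from the papers cited above.

\section{Wigner and Husimi functions}\label{notions}

\subsection{The Wigner function}
For $\zeta=(\zeta_1,\dots,\zeta_j)$ with $\zeta_k=(\xi_k,\eta_k)\in\R^d\times\R^d$, set
$$
w(\zeta):=\exp\Big(i\sum_{k=1}^j(\xi_k\cdot x_k-\eta_k\cdot p_k)\Big),\qquad|\zeta|_1:=\sum_{k=1}^j(|\xi_k|+|\eta_k|).
$$
The Wigner function of a trace-class operator $F$ on $L^2(\R^{dj})$ enters only through its symplectic Fourier transform, which is $\Tr(Fw(\zeta))$. The analytic norms are
$$
\|F\|_\beta:=\sup_\zeta e^{\beta|\zeta|_1}|\Tr(Fw(\zeta))|.
$$
The weight $|\zeta|_1$ is the one used in the proofs of \cite{GPP}. Using Euclidean lengths in $\R^{dj}$ instead gives the same norm for $j=1$ and a smaller one for $j>1$, so our estimates cover that convention too.

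\subsection{The Husimi function}
Let $\gamma(x):=(\pi\hbar)^{-d/4}e^{-|x|^2/2\hbar}$, and let $\gamma_{q,v}(x):=\gamma(x-q)e^{iv\cdot x/\hbar}$ be the coherent states. A T\"oplitz density operator is a mixture of coherent states. The Husimi function of a density operator $F$ is
$$
\Hus[F](q,v):=(2\pi\hbar)^{-d}\langle\gamma_{q,v},F\gamma_{q,v}\rangle.
$$
By a \emph{commuting tuple} we mean a finite family of self-adjoint operators whose spectral projections commute. The following fact goes back to Arthurs and Kelly \cite{AK}.

\begin{Lem}\label{husimi}
On $L^2(\R^d_x)\otimes L^2(\R^d_y)$, put $p':=-i\hbar\nabla_y$. Then $(x-y,\,p+p')$ is a commuting $2d$-tuple, and its joint law in the state $F\otimes|\gamma\rangle\langle\gamma|$ has density $\Hus[F]$.
\end{Lem}

\begin{proof}
The unitary map $\Theta\mapsto(2\pi\hbar)^{-d/2}\int\Theta(x,x-q)e^{-iv\cdot x/\hbar}dx$ turns this tuple into multiplication by $(q,v)$. It sends $\varphi\otimes\gamma$ to $(2\pi\hbar)^{-d/2}\langle\gamma_{q,v},\varphi\rangle$. This proves the claim for pure states, and the general case follows by diagonalizing $F$.
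\end{proof}

For $j$ particles, replace $d$ by $dj$. We compare Husimi functions in the transport distance $\dist$ with cost $\min(1,|z-z'|)$. By Kantorovich duality \cite[Theorem 1.14]{Vil}, $\dist(\mu,\nu)$ is the supremum of $\int f\,d(\mu-\nu)$ over all $f$ with $|f(z)-f(z')|\le\min(1,|z-z'|)$. Normalizing $f(0)=0$ gives
\begin{equation}\label{dual}
\dist(\mu,\nu)\le\sup\Big\{\int f\,d(\mu-\nu):\ \|f\|_\infty\le1,\ \Lip(f)\le1\Big\}.
\end{equation}

\section{The results}\label{results}

Throughout, $F^N$ and $F$ solve \eqref{vN} and \eqref{H}. The datum $F^{in}$ may depend on $\hbar$.

\subsection{The case of a Lipschitz force}

\begin{Thm}\label{mainL}
Let $\Phi$ be real, even and bounded, with Lipschitz gradient. Set
$$
L:=\max\big(1,\|\nabla\Phi\|_\infty,\Lip(\nabla\Phi)\big),\qquad\kappa_N:=\log_2(4N).
$$
For every $\hbar>0$, every density operator $F^{in}$, all $1\le j\le N$ and all $t\in\R$,
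\begin{equation}\label{rate}
\dist\big(\Hus[F_j^N(t)],\Hus[F(t)^{\otimes j}]\big)\le9\,d\,j^{5/2}\sqrt{\frac{L\kappa_N}N}\;e^{|t|\sqrt{6dL\kappa_N}}.
\end{equation}
\end{Thm}

The constant $L$ is finite, because a bounded function with Lipschitz gradient has bounded gradient.

Theorem 3.1 of \cite{GPP} says that, for T\"oplitz data and fixed $j$ and $T$, the supremum over $\hbar>0$ and $|t|\le T$ of the square of this distance is at most
$$
(1+o(1))\,\frac{64(\log2)\,jdT\|\Phi\|_\infty(1+e^{\Lambda T})}{\log\log N},\qquad\Lambda:=3+4\Lip(\nabla\Phi)^2.
$$
That statement is trivial if $\|\Phi\|_\infty$ is zero or infinite. In all other cases it follows from \eqref{rate}, which bounds the same supremum by $N^{-1+o(1)}$.

\subsection{The case of an analytic potential}
Here the Fourier transform is normalized so that $\Phi(x)=\Phi(0)+\int\widehat\Phi(h)(e^{ih\cdot x}-1)\,dh$.

\begin{Thm}\label{mainA}
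Let $0<\beta<\beta'$ and $M:=\|F^{in}\|_{\beta'}<\infty$. Let $T\in(0,1)$ satisfy
\begin{equation}\label{T}
\begin{gathered}
\lambda:=4M(1+T)\int|h||\widehat\Phi(h)|e^{2\beta'(1+T)|h|}dh<\infty,\\
\beta\le(1-T)(\beta'-\lambda T).
\end{gathered}
\end{equation}
Then, for every $\hbar>0$, all $1\le j\le N$ and all $|t|\le T$,
\begin{equation}\label{rateA}
\|F_j^N(t)-F(t)^{\otimes j}\|_\beta\le\frac{4j}{3N}M^j.
\end{equation}
\end{Thm}

This contains Theorem 3.2 of \cite{GPP}. The time $T$ in that theorem is, by its definition in \cite[Section 4]{GPP}, the one that gives equality in the second line of \eqref{T}. (That definition presupposes $\lambda<\infty$, although the statement in \cite{GPP} displays only the weight $e^{\beta'|h|}$.) The constant $C(j,|t|/T)$ there is at least $2(j+1)$, so it exceeds $4j/3$. Finally, since $j\le2^j$, the right side of \eqref{rateA} is at most $\frac43N^{-\log2/\log(4M)}$ whenever $j\le\log N/\log(4M)$. This includes the range of growing $j$ for which \cite{GPP} asserts convergence.

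\subsection{The Vlasov equation}
For a function $f$ on the $j$-particle phase space, define $\|f\|_\beta$ as above, with $\int fe^{i(\xi\cdot x-\eta\cdot v)}dx\,dv$ in place of $\Tr(Fw(\zeta))$. The same proof gives the classical result of \cite{GPP}.

\begin{Thm}\label{mainC}
Let $f^{in}$ be a probability density on $\R^{2d}$, and assume the hypotheses of Theorem \ref{mainA} with $M:=\|f^{in}\|_{\beta'}$. Let $f^N$ solve the $N$-body Liouville equation with datum $(f^{in})^{\otimes N}$, and let $f$ solve the Vlasov equation with datum $f^{in}$. Then $\|f_j^N(t)-f(t)^{\otimes j}\|_\beta\le4jM^j/(3N)$ for $1\le j\le N$ and $|t|\le T$.
\end{Thm}

All proofs are written for $t\ge0$. Negative times follow by time reversal.

\part{Analytic data}\label{partA}

\section{Bounds on the hierarchies}

Let $w_t(\zeta)$ be $w(\zeta)$ with each $\eta_k$ replaced by $\eta_k^t:=\eta_k+t\xi_k$. It is a function of the $p_k$ and the $x_k-tp_k$, so its expectation is constant under the free evolution. Set
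$$
g_j^N(t,\zeta):=\Tr\big(F_j^N(t)w_t(\zeta)\big),\qquad g_j(t,\zeta):=\Tr\big(F(t)^{\otimes j}w_t(\zeta)\big).
$$
These functions are bounded by $1$ and have the same initial value $g_j^{in}$.

Put $\sigma(a):=\frac2\hbar\sin\frac{\hbar a}2$ and $\theta:=(h,-th)$. Let $\theta_k$ be the vector with $\theta$ in slot $k$ and zeros elsewhere. The Weyl relations give
$$
\tfrac i\hbar\big[e^{ih\cdot(x_k-x_l)},w_t(\zeta)\big]=-\sigma\big(h\cdot(\eta_k^t-\eta_l^t)\big)\,w_t(\zeta+\theta_k-\theta_l).
$$
Use this in \eqref{vN} with $\zeta_{j+1}=\dots=\zeta_N=0$. Pairs with $k,l>j$ contribute nothing. For $k\le j<l$, the $N-j$ values of $l$ contribute equally, by symmetry. Hence
\begin{equation}\label{hierN}
g_j^N=g_j^{in}+\tfrac1NAg_j^N+\big(1-\tfrac jN\big)Bg_{j+1}^N,\qquad1\le j\le N,
\end{equation}
where the last term is absent for $j=N$. Here $Au$ and $Bu$ vanish at $t=0$, and
\begin{align*}
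\partial_t(Au)(t,\zeta)&=-\sum_{k<l\le j}\int\widehat\Phi(h)\,\sigma\big(h\cdot(\eta_k^t-\eta_l^t)\big)\,u(t,\zeta+\theta_k-\theta_l)\,dh,\\
\partial_t(Bu)(t,\zeta)&=-\sum_{k\le j}\int\widehat\Phi(h)\,\sigma(h\cdot\eta_k^t)\,u(t,\zeta+\theta_k,-\theta)\,dh.
\end{align*}
Since $\int e^{-ih\cdot x}\rho_t(x)dx=g_1(t,-\theta)$, the same computation for \eqref{H} gives
\begin{equation}\label{hierH}
g_j=g_j^{in}+Bg_{j+1},\qquad j\ge1.
\end{equation}

For $0\le b\le\beta'$, define
$$
[u]_b:=\sup_{0\le t\le T}\sup_\zeta e^{(b-\lambda t)|\zeta|_1}|u(t,\zeta)|.
$$
We use two values of $b$. The value $b=\beta'$ gives the estimate we want. The value $b=0$ serves to justify the expansions, since $[u]_0\le\|u\|_\infty$.

\begin{Lem}\label{AB}
For functions $u$ of $j$ and of $j+1$ slots respectively,
$$
[Au]_b\le\frac j{4M}[u]_b,\qquad[Bu]_b\le\frac1{4M}[u]_b.
$$
\end{Lem}

\begin{proof}
In both integrals, the length of the argument of $u$ differs from $|\zeta|_1$ by at most $2(1+T)|h|$. By \eqref{T}, $|b-\lambda t|\le\beta'$. Since $|\sigma(a)|\le|a|$, the factors $|\sigma|$ add up to at most $(1+T)|h||\zeta|_1$ for $B$, and to at most $j$ times this for $A$. By the definition of $\lambda$,
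$$
|Bu(t,\zeta)|\le\frac{[u]_b}{4M}\int_0^t\lambda|\zeta|_1e^{-(b-\lambda s)|\zeta|_1}ds\le\frac{[u]_b}{4M}e^{-(b-\lambda t)|\zeta|_1}.
$$
The same bound holds for $A$ with the extra factor $j$.
\end{proof}

\section{Comparison with Hartree}

\begin{proof}[Proof of Theorem \ref{mainA}]
Note that $M\ge\Tr F^{in}=1$ and $[g_j^{in}]_{\beta'}\le M^j$. Iterating \eqref{hierH} gives $g_j=\sum_{n\ge0}B^ng_{j+n}^{in}$, because the remainder satisfies $[B^ng_{j+n}]_0\le4^{-n}$. Therefore
$$
[g_j]_{\beta'}\le\sum_{n\ge0}(4M)^{-n}M^{j+n}=\tfrac43M^j.
$$

By \eqref{hierN} and \eqref{hierH}, the differences $u_j:=g_j^N-g_j$, $1\le j\le N$, solve $u=r+\mathcal Ku$, where
$$
r_j:=\tfrac1NAg_j-\tfrac jNBg_{j+1},\qquad(\mathcal Ku)_j:=\tfrac1NAu_j+\big(1-\tfrac jN\big)Bu_{j+1}.
$$
Lemma \ref{AB} gives $[r_j]_{\beta'}\le\frac2{3N}jM^j$. It also shows that, for the norm $\max_{j\le N}[u_j]_b/(jM^j)$, the operator $\mathcal K$ has norm at most
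$$
\max_{j\le N}\Big(\frac jN\cdot\frac1{4M}+\Big(1-\frac jN\Big)\frac{j+1}{4j}\Big)\le\frac12.
$$
Since $u$ is bounded, the case $b=0$ yields $u=\sum_{n\ge0}\mathcal K^nr$. The case $b=\beta'$ then yields $[u_j]_{\beta'}\le\frac4{3N}jM^j$.

Finally, $\Tr\big((F_j^N(t)-F(t)^{\otimes j})w(\zeta)\big)=u_j(t,\zeta')$ with $\zeta_k':=(\xi_k,\eta_k-t\xi_k)$. Since $|\zeta'|_1\ge(1-T)|\zeta|_1$, condition \eqref{T} gives $(\beta'-\lambda t)|\zeta'|_1\ge\beta|\zeta|_1$. This proves \eqref{rateA}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainC}]
Test the Liouville and Vlasov equations against $\exp\big(i\sum_k(\xi_k\cdot x_k-\eta_k^t\cdot v_k)\big)$. This gives \eqref{hierN} and \eqref{hierH} with $\sigma(a)=a$. The only property of $\sigma$ used above was $|\sigma(a)|\le|a|$.
\end{proof}

\part{Coupling}\label{partL}

\section{Lipschitz functions of operators}

For a tuple $D$ of bounded operators, write $\|D\|:=\sup_{|\xi|=1}\|\xi\cdot D\|$, with $\xi$ real. Two commuting $n$-tuples $X$ and $Y$ have \emph{bounded difference} $X-Y=D$ if $\xi\cdot X=\xi\cdot Y+\xi\cdot D$, as self-adjoint operators, for all $\xi\in\R^n$. We do not assume that $X$ commutes with $Y$.

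The next lemma is a quasicommutator estimate of the kind proved in \cite{AP,NP}. As in those papers, we split $f$ into dyadic scales.

\begin{Lem}\label{lip}
Let $X,Y$ be commuting $n$-tuples on a separable Hilbert space $\mathcal H$, with bounded difference. Let $\Pi$ be an orthogonal projection commuting with $Y$. If $f:\R^n\to\R^{n'}$ satisfies $\|f\|_\infty\le1$ and $\Lip(f)\le1$, then for every $N\ge1$,
$$
\|(f(X)-f(Y))\Pi\|\le n\kappa_N\|(X-Y)\Pi\|+2\sqrt{n/N}.
$$
\end{Lem}

\begin{proof}
By the definition of the norm of a tuple, we may take $f$ scalar. Put $\delta:=\|(X-Y)\Pi\|$. Duhamel's formula gives
$$
(e^{i\xi\cdot X}-e^{i\xi\cdot Y})\Pi=i\int_0^1e^{i\tau\xi\cdot X}\,\xi\cdot(X-Y)\Pi\,e^{i(1-\tau)\xi\cdot Y}d\tau.
$$
This operator has norm at most $|\xi|\delta$. Taking adjoints and changing the sign of $\xi$, we get the same bound with $\Pi$ on the left.

\smallskip\noindent\emph{One scale.}
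Let $G_s$ be the centered Gaussian density on $\R^n$ with covariance $sI$. Let $\chi:=\sqrt{G_s}$, so that $\|\nabla\chi\|_2=\frac12\sqrt{n/s}$. Define
$$
I_X:\mathcal H\to L^2(\R^n;\mathcal H),\qquad(I_X\Theta)(z):=\chi(z-X)\Theta.
$$
By the spectral theorem, $I_X$ is an isometry, and $(G_s\star a)(X)=I_X^*\,a\,I_X$ for every bounded function $a(z)$. The Fourier transform of $I_X\Theta$ is $\widehat\chi(\xi)e^{-i\xi\cdot X}\Theta$. By Plancherel's theorem, $(I_X-I_Y)\Pi$ and $\Pi(I_X-I_Y)$ therefore have norm at most $\delta\|\nabla\chi\|_2$. Here $\Pi$ acts pointwise on $L^2(\R^n;\mathcal H)$. Since $aI_Y\Pi=\Pi aI_Y$,
$$
(I_X^*aI_X-I_Y^*aI_Y)\Pi=I_X^*a\,(I_X-I_Y)\Pi+\big(\Pi(I_X-I_Y)\big)^*aI_Y.
$$
Consequently
\begin{equation}\label{scale}
\big\|\big((G_s\star a)(X)-(G_s\star a)(Y)\big)\Pi\big\|\le\sqrt{n/s}\,\|a\|_\infty\,\delta.
\end{equation}

\smallskip\noindent\emph{Summing the scales.}
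Let $s_k:=2^{-k}$ and $a_k:=f-G_{s_k}\star f$. Since $\Lip(f)\le1$, we have $\|a_k\|_\infty\le\sqrt{ns_k}$. The identity $G_{s_k}\star G_{s_k}=G_{s_{k-1}}$ gives the telescoping sum
$$
f=G_1\star f+\sum_{k=1}^mG_{s_k}\star a_k+a_m,\qquad m:=\lceil\log_2N\rceil.
$$
By \eqref{scale}, each of the first $m+1\le\kappa_N$ terms contributes at most $n\delta$. The last contributes at most $2\|a_m\|_\infty\le2\sqrt{n/N}$.
\end{proof}

\section{Proof of Theorem \ref{mainL}}

\noindent\textit{Step 1: Newton's equations.}
Diagonalize $F^{in}=\sum_m\alpha_m|\varphi_m\rangle\langle\varphi_m|$, let $(e_m)$ be the standard basis of $\ell^2$, and form the unit vector
$$
\psi:=\sum_m\sqrt{\alpha_m}\,\varphi_m\otimes e_m\otimes\gamma\ \in\ \mathfrak h:=L^2(\R^d_x)\otimes\ell^2\otimes L^2(\R^d_y).
$$
Its reduced state in the variables $(x,y)$ is $F^{in}\otimes|\gamma\rangle\langle\gamma|$. The variable $y$ is needed only in Step 5.

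We work on $\mathfrak h^{\otimes N}$. Let $U_H(t)$ be the one-particle propagator of $\frac12|p|^2+\Phi\star\rho_t$, so that $F(t)=U_H(t)F^{in}U_H(t)^*$. Let $U(t):=e^{-itH_N/\hbar}$ and $\bar U(t):=U_H(t)^{\otimes N}$, both acting on the $x$ variables only. Define
$$
X_k:=U^*x_kU,\quad P_k:=U^*p_kU,\qquad Y_k:=\bar U^*x_k\bar U,\quad Q_k:=\bar U^*p_k\bar U.
$$
Note that $Y_k$ and $Q_k$ act only on the $k$th factor of $\mathfrak h^{\otimes N}$. With $K:=-\nabla\Phi$, the Heisenberg equations read
\begin{equation}\label{newton}
\begin{aligned}
\dot X_k&=P_k,&\qquad\dot P_k&=\frac1N\sum_{l=1}^NK(X_k-X_l),\\
\dot Y_k&=Q_k,&\dot Q_k&=(K\star\rho_t)(Y_k),
\end{aligned}
\end{equation}
and the two systems have the same initial values.

These equations hold on the common domain $\Sigma$ of all the $x_k,p_k,y_k,p'_k$. Indeed, the free group is strongly continuous on $\Sigma$ with its graph norm, and both potentials act boundedly on $\Sigma$ because they are bounded and Lipschitz. By the Dyson series, $U$, $\bar U$ and their inverses preserve $\Sigma$, and one may differentiate in the interaction picture.

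Since $K$ is bounded, \eqref{newton} shows that $P_k-Q_k$ and $X_k-Y_k$ extend to bounded operators, norm continuous in $t$. Moreover $\Sigma$ is a core for each real linear combination of positions and momenta, and hence for its conjugates by $U$ and $\bar U$. So all the tuples compared below have bounded difference.

\medskip\noindent\textit{Step 2: the norm.}
We want to estimate operators on the vector $\psi^{\otimes N}$. The projection onto this vector does not commute with $Y_k$, so we also allow some particles to be in an arbitrary state. For $S\subset\{1,\dots,N\}$, let $\Pi_S$ act as the identity on the factors in $S$ and as $|\psi\rangle\langle\psi|$ on each of the others. For a tuple $D$ of bounded operators, set
$$
\tn D:=\max_S\frac{\|D\Pi_S\|}{1+|S|}.
$$
For a single operator, taking $S=\emptyset$ gives $\|D\psi^{\otimes N}\|\le\tn D$.

Let $X,Y,f$ be as in Lemma \ref{lip}, and suppose that $Y$ acts only on the factors in a set $J$. Then $\Pi_{S\cup J}$ commutes with $Y$. Also $\Pi_S=\Pi_{S\cup J}\Pi_S$ and $1+|S\cup J|\le(1+|J|)(1+|S|)$. The lemma, applied with $\Pi=\Pi_{S\cup J}$, therefore gives
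\begin{equation}\label{stab}
\tn{f(X)-f(Y)}\le(1+|J|)\,n\kappa_N\tn{X-Y}+2\sqrt{n/N}.
\end{equation}

\medskip\noindent\textit{Step 3: the law of large numbers.}
We claim that
\begin{equation}\label{lln}
E_k:=\frac1N\sum_{l=1}^NK(Y_k-Y_l)-(K\star\rho_t)(Y_k)\quad\text{satisfies}\quad\tn{E_k}\le\frac{3L}{\sqrt N}.
\end{equation}
Take unit vectors $\xi\in\R^d$ and $\Theta\in\operatorname{ran}\Pi_S$. Regard $x_1,\dots,x_N$ as random variables, distributed according to the position density of $\bar U(t)\Theta$. Then
$$
\|\xi\cdot E_k\Theta\|^2=\mathbf E\Big|\frac1N\sum_{l=1}^NR_l\Big|^2,\qquad R_l:=\xi\cdot\big(K(x_k-x_l)-(K\star\rho_t)(x_k)\big).
$$
In $\bar U(t)\Theta$, each particle outside $S$ is a tensor factor equal to $U_H(t)\psi$. Hence the $x_l$ with $l\notin S\cup\{k\}$ have law $\rho_t$, and are independent of each other and of $x_k$. Given $x_k$, the corresponding $R_l$ are independent and centered, with variance at most $L^2$. There are at most $1+|S|$ other terms, each bounded by $2L$. Thus
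$$
\|\xi\cdot E_k\Theta\|\le\frac L{\sqrt N}+\frac{2L(1+|S|)}N,
$$
which proves \eqref{lln}.

\medskip\noindent\textit{Step 4: Gronwall's lemma.}
Set
$$
\delta(t):=\max_k\tn{X_k-Y_k},\qquad\varepsilon(t):=\max_k\tn{P_k-Q_k},\qquad\omega:=\sqrt{6dL\kappa_N}\ge1.
$$
By \eqref{newton},
$$
\dot P_k-\dot Q_k=\frac1N\sum_{l=1}^N\big(K(X_k-X_l)-K(Y_k-Y_l)\big)+E_k.
$$
Apply \eqref{stab} to $f=K/L$ and the commuting $d$-tuples $X_k-X_l$ and $Y_k-Y_l$, with $J=\{k,l\}$. Each summand then has norm $\tn{\cdot}$ at most $\omega^2\delta+2L\sqrt{d/N}$. Together with \eqref{lln}, this gives
$$
\delta(t)\le\int_0^t\varepsilon(s)\,ds,\qquad\varepsilon(t)\le\int_0^t\Big(\omega^2\delta(s)+5L\sqrt{d/N}\Big)ds.
$$
Gronwall's lemma for $\omega\delta+\varepsilon$ yields
\begin{equation}\label{gron}
\delta+\varepsilon\le\omega\delta+\varepsilon\le5L\sqrt{\frac dN}\;\frac{e^{\omega t}-1}\omega=5\sqrt{\frac L{6\kappa_NN}}\,(e^{\omega t}-1).
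\end{equation}
Because Newton's equations are of second order, the logarithm $\kappa_N$ enters the exponent only through its square root.

\medskip\noindent\textit{Step 5: the Husimi functions.}
Let $z:=(x_k-y_k,\,p_k+p_k')_{k\le j}$, and consider the commuting $2dj$-tuples $Z:=U^*zU$ and $\bar Z:=\bar U^*z\bar U$. By Lemma \ref{husimi}, their laws in the state $\psi^{\otimes N}$ are $\Hus[F_j^N(t)]$ and $\Hus[F(t)^{\otimes j}]$. The tuple $\bar Z$ acts only on the first $j$ factors. The auxiliary variables cancel in the difference:
$$
Z-\bar Z=(X_k-Y_k,\,P_k-Q_k)_{k\le j},\qquad\text{so}\qquad\tn{Z-\bar Z}\le\sqrt j\,(\delta+\varepsilon).
$$
If $\|f\|_\infty\le1$ and $\Lip(f)\le1$, then \eqref{stab} and \eqref{gron} give
\begin{align*}
\Big|\int f\,\big(\Hus[F_j^N(t)]-\Hus[F(t)^{\otimes j}]\big)\Big|
&=\big|\langle\psi^{\otimes N},(f(Z)-f(\bar Z))\psi^{\otimes N}\rangle\big|\\
&\le(1+j)\,2dj\,\kappa_N\sqrt j\,(\delta+\varepsilon)+2\sqrt{2dj/N}\\
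&\le d\,j^{5/2}\sqrt{\frac{L\kappa_N}N}\Big(\frac{20}{\sqrt6}(e^{\omega t}-1)+2\sqrt2\Big).
\end{align*}
The last bracket is at most $9e^{\omega t}$. By \eqref{dual}, this proves \eqref{rate}.\qed

\end{document}
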